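\documentclass[a4paper,12pt]{amsart}
\usepackage{amsfonts,amsthm,amssymb,amsmath,enumerate}

\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\renewcommand\Re{\operatorname{Re}}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}

\begin{document}
\title[Hyperinvariant subspaces of weighted shifts]{Hyperinvariant subspaces of bilateral shifts with monotone weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An old problem asks whether every weighted space $\ell^2(\Z,\omega)$ on which translations are bounded has a non-trivial translation invariant subspace. We solve it for all weights which are eventually monotone on each half-axis and satisfy $\omega_{k+1}/\omega_k\to1$. We assume no convexity, no growth restriction and no relation between the two tails. It follows that every invertible bilateral weighted shift whose weight sequence is monotone at both ends has a non-trivial hyperinvariant subspace, and so does every power bounded one whose weights tend to $1$. The main tool is a family of outer functions whose logarithmic modulus has mean zero on short arcs.
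\end{abstract}

\maketitle

\section{Introduction}

By a classical theorem of Wiener, a translation invariant subspace of $\ell^2(\Z)$ consists of the Fourier series which vanish on a fixed subset of the unit circle $\T$. Non-trivial subspaces of this kind exist because two non-zero functions on $\T$ can have product zero. If a weight $\omega:\Z\to(0,\infty)$ is inserted in the norm,
\[
\Big\|\sum_{k\in\Z}f_kz^k\Big\|_X^2=\sum_{k\in\Z}|f_k|^2\omega_k^2,
\]
then this explanation may fail. The elements of the space $X=\ell^2(\Z,\omega)$ need not be functions, and those which are may form a quasianalytic class.

Assume that the shift $Tf=zf$ is bounded and invertible on $X$. Is there always a non-trivial closed subspace invariant under both $T$ and $T^{-1}$? Such a subspace is \textit{hyperinvariant}, that is, invariant under every operator commuting with $T$. The question is thus the hyperinvariant subspace problem for bilateral weighted shifts, recorded in the 1974 survey of Shields \cite{shields}. The known answers for quasianalytic weights all tie one tail of $\omega$ to the other. In this paper we settle the problem for monotone tails which are unrelated.

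\subsection{Background and some notation}

The operator $T$ is unitarily equivalent to the bilateral weighted shift with weights $\lambda_k=\omega_{k+1}/\omega_k$. We normalize $\omega_0=1$. The dual of $X$ is the space $Y$ of formal Laurent series with
\[
\|g\|_Y^2=\sum_{k\in\Z}|g_k|^2\omega_{-k}^{-2}<\infty .
\]
For $f\in X$ and $g\in Y$, the product $fg$ has coefficients $(fg)_k=\sum_jf_jg_{k-j}$, each of which is a bounded bilinear form. We say that $\omega$ \textit{has zero divisors} if $fg=0$ for some non-zero $f\in X$ and $g\in Y$. In that case $T$ has a non-trivial hyperinvariant subspace (Lemma \ref{hyper}).

\subsection{The considered class of weights}

Our standing assumption is that
\begin{equation}\label{Ratio}\tag{Ratio}
\lim_{|k|\to\infty}\omega_{k+1}/\omega_k=1 .
\end{equation}
It says that $T$ is a compact perturbation of the unweighted shift. The two tails of $\omega$ are described by
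\[
\alpha(k)=-\log\omega_k,\qquad \beta(k)=\log\omega_{-k},\qquad k\geq1,
\]
and our second condition is that
\begin{equation}\label{Mon}\tag{Mon}
\text{each of the sequences $\alpha$ and $\beta$ is eventually monotone.}
\end{equation}

\subsection{Main result}

\begin{mainthm}\label{thmA}
Every weight which satisfies \eqref{Ratio} and \eqref{Mon} has zero divisors. In particular, $T$ has a non-trivial hyperinvariant subspace.
\end{mainthm}

Monotonicity can be dropped if the orbits $\|T^k1\|=\omega_k$ and $\|T^{*k}1\|=1/\omega_{-k}$ decay fast enough.

\begin{mainthm}\label{thmB}
Assume \eqref{Ratio}, and that $\omega_k+1/\omega_{-k}=O(\exp(-k^\delta))$ as $k\to+\infty$, for some $\delta>0$. Then $\omega$ has zero divisors.
\end{mainthm}

In terms of the shift weights, Theorem \ref{thmA} has the following consequence.

\begin{maincor}\label{corC}
An invertible bilateral weighted shift with positive weights $\lambda_k$ has a non-trivial hyperinvariant subspace in each of these cases:
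\begin{enumerate}[(i)]
\item $\lambda_k$ is eventually monotone as $k\to+\infty$ and as $k\to-\infty$;
\item the shift is power bounded and $\lambda_k\to1$ as $|k|\to\infty$.
\end{enumerate}
\end{maincor}

We do not settle the question of Shields for arbitrary weights. Condition \eqref{Ratio} is used throughout, and monotonicity is essential in Proposition \ref{slow}.

\subsection{Work of Domar, Esterle, Volberg and Atzmon}

The non-quasianalytic case goes back to Wermer \cite{wermer}. Beyond it, Domar \cite{domar} used entire functions to treat weights for which $\log\omega$ is odd up to a non-quasianalytic error and has suitably summable second differences. Atzmon \cite{atzmon} treated even weights. Esterle \cite{esterle} used singular inner functions to solve the problem for $\alpha=0$ and $\beta$ increasing subexponentially to infinity. Esterle and Volberg \cite{ev} developed a theory for weights in which one tail dominates the other, under regularity assumptions of convexity type.

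To our knowledge, the problem has remained open even for very smooth weights such as
\[
\alpha(k)=\frac{k}{\log k},\qquad \beta(k)=\Big(1+\frac12\sin\log\log k\Big)\frac{k}{\log k},\qquad k\geq3,
\]
where neither tail dominates and $\sum_k|\alpha(k)-\beta(k)|/k^2=\infty$. Theorem \ref{thmA} covers these, as well as monotone weights with no convexity at all.

\subsection{Malman's outer functions}

Our starting point is Malman's proof in \cite{malman} of a conjecture of Kriete and MacCluer on mean-square polynomial approximation. He uses outer functions whose logarithmic modulus is prescribed on a part of each of many short arcs, and is compensated on the rest so as to have mean zero there. Such a function is close to $1$ inside the unit disk $\D$, although it is far from $1$ on $\T$.

When $\alpha$ and $\beta$ tend to $+\infty$, an outer function $O$ of this type is close to $1$ in both $X$ and $Y$. Passing from $(f,g)$ to $(fO,g/O)$ then keeps the product and hardly moves the pair, but resets $|f|$ on a fixed portion of $\T$. We next multiply by a second zero-free function, which oscillates much faster and has the largest amplitude that the norms permit. At this amplitude a fixed fraction of $\|fg\|_{L^1}$ can be removed, at a cost comparable to $\|fg\|_{L^1}^{1/2}$.

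The iteration of this step is modelled on the technique of Scott Brown \cite{brown}. In Proposition \ref{slow} we also use a variation which is standard in extremal problems for zero-free functions; see \cite{abks}.

\subsection{Structure of the rest of the paper}

Section \ref{prelim} contains conventions and the iteration. In Section \ref{reduction} the outer functions reduce the main case to the construction of certain periodic blocks, which is carried out in Section \ref{blocks}. Section \ref{final} treats the remaining configurations of tails and completes the proofs.

\section{Preliminaries and conventions}\label{prelim}

The norms $\|\cdot\|_p$ refer to the normalized Lebesgue measure $m$ on $\T$, and $\A$ is the algebra of functions holomorphic near $\T$. By \eqref{Ratio}, for every $\varepsilon>0$ we have $\omega_{k+j}/\omega_k\leq C_\varepsilon e^{\varepsilon|j|}$ for all $j,k$. So the elements of $\A$ belong to $X$ and $Y$, and are bounded multipliers of both spaces. For $k\geq1$,
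\[
\|z^k\|_X=e^{-\alpha(k)},\qquad \|z^k\|_Y=e^{-\beta(k)},\qquad \|z^{-k}\|_Y=e^{\alpha(k)} .
\]

\subsection{Symmetries and the commutant}

Interchanging $X$ and $Y$ replaces $(\alpha,\beta)$ by $(\beta,\alpha)$. The substitution $z\mapsto1/z$ replaces $(\alpha,\beta)$ by $(-\beta,-\alpha)$. Neither affects the existence of zero divisors. The next lemma is well known \cite{shields}.

\begin{lem}\label{hyper}
If $f\in X$ and $g\in Y$ are non-zero and $fg=0$, then the closed span of $\{z^kf\}_{k\in\Z}$ is a non-trivial hyperinvariant subspace of $T$.
\end{lem}

\begin{proof}
The non-zero functional $x\mapsto(xg)_0$ annihilates the span. Let $A$ commute with $T$, and let $R_\theta$ be the rotations of $X$. The averages of $R_\theta AR_{-\theta}$ against the Fej\'er kernels converge strongly to $A$. Testing on monomials shows that they are the operators of multiplication by the Fej\'er means of $A1$. Hence they are polynomials in $T$ and $T^{-1}$.
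\end{proof}

\subsection{Periodic functions}

\begin{lem}\label{sampling}
Let $F\in\A$ be non-zero. For all large $n$ and all $\xi\in\A$ with $\xi_0=0$,
\[
\|F\,\xi(z^n)\|_X\leq2\|F\|_2\,\|\xi(z^n)\|_X .
\]
The same holds in $Y$.
\end{lem}

\begin{proof}
The Laurent series of $F$ converges in multiplier norm. So it suffices to prove the inequality with $3/2$ in place of $2$ for a trigonometric polynomial of some degree $D$. For $n>2D$, the terms $\xi_kFz^{nk}$ have disjoint spectra. By \eqref{Ratio}, $\omega_{nk+j}/\omega_{nk}\to1$ as $n\to\infty$, uniformly in $k\neq0$ and $|j|\leq D$. The claim follows.
\end{proof}

If $F_1,F_2$ are fixed continuous functions and $\nu$ ranges over a bounded subset of $L^1$, then
\begin{equation}\label{average}
\int_\T|F_1+F_2\,\nu(z^n)|\,dm=\int_\T\int_\T|F_1(z)+F_2(z)\nu(w)|\,dm(w)\,dm(z)+o(1)
\end{equation}
uniformly as $n\to\infty$. To see this, replace $F_1$ and $F_2$ by constants on each of $n$ equal arcs.

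\subsection{The iteration}

\begin{lem}\label{iteration}
Let $\mathcal C\subset\A\times\A$ contain pairs with $\|f\|_X=\|g\|_Y=1$ and $\|fg\|_1$ arbitrarily small. Suppose that there are constants $C$ and $\vartheta<1$ such that for each $(f,g)\in\mathcal C$ with $fg\neq0$, some $(\tilde f,\tilde g)\in\mathcal C$ satisfies
\[
\|\tilde f-f\|_X+\|\tilde g-g\|_Y\leq C\|fg\|_1^{1/2},\qquad \|\tilde f\tilde g\|_1\leq\vartheta\|fg\|_1 .
\]
Then $\omega$ has zero divisors.
\end{lem}

\begin{proof}
Start from unit vectors with $C\|fg\|_1^{1/2}<1-\sqrt\vartheta$ and iterate, stopping if the product vanishes. The pairs converge in $X\times Y$. Their total displacement is less than $1$, so both limits are non-zero. The products tend to $0$ in $L^1$, so every coefficient of the product of the limits is zero.
\end{proof}

\section{Reduction to a periodic problem}\label{reduction}

In this section and the next we assume that $\alpha(k)\to+\infty$ and $\beta(k)\to+\infty$.

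\subsection{Resetting the modulus}

The following is our version of the construction in \cite{malman}. It is important that the lower bound in (ii) has only half the exponent of the upper bound.

\begin{lem}\label{outer}
Let $b$ be a real trigonometric polynomial, let $\kappa\geq\max(1,\|b\|_\infty)$ and $\varepsilon>0$, and let $h$ be continuous on $\T$. There is an entire zero-free function $O$ such that
\begin{enumerate}[(i)]
\item $\|O-1\|_X+\|1/O-1\|_Y<\varepsilon$,
\item $e^{-(b+\kappa)/2-1}\leq|O|\leq e^{b+\kappa+1}$ on $\T$,
\item $|O|\geq e^{b+\kappa-1}$ on a set $G\subset\T$ with $\int_G|h|\,dm\geq\|h\|_1/5$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a continuous function $u$ on $\T$ of mean zero, with $-1/2\leq u\leq1$ and $u=1$ on an arc $I$ of measure $1/4$. Choose an analytic polynomial $U$ with $U(0)=0$ and $|\Re U-u|\leq1/(2\kappa)$ on $\T$. For $p>\deg b$, put
\[
O=\exp\big((b+\kappa)\,U(z^p)\big),\qquad G=\{z\in\T:z^p\in I\}.
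\]
The exponent is an analytic polynomial with spectrum in $[p-\deg b,\infty)$. Since $0\leq b+\kappa\leq2\kappa$, we have $|\log|O|-(b+\kappa)u(z^p)|\leq1$ on $\T$. This gives (ii), and it gives (iii) when $p$ is large.

The functions $O-1$ and $1/O-1$ are bounded independently of $p$ and have spectrum in $[p-\deg b,\infty)$. As $\alpha,\beta\to+\infty$, (i) holds for large $p$.
\end{proof}

\subsection{Periodic blocks}

\begin{defn}
The pair $(X,Y)$ \textit{admits blocks} if there is a constant $C_0\geq1$ with the following property. For arbitrarily small $R>0$, there are arbitrarily large integers $n$ for which one can find a function $\varphi$, holomorphic and zero-free near $\overline\D$ with $\varphi(0)=1$, and a function $\psi\in\A$ with $\psi_0=0$, such that
\begin{equation}\label{B1}\tag{B1}
\|\varphi(z^n)-1\|_X\leq R,\qquad \|1/\varphi(z^n)-1\|_Y\leq R,\qquad \|\psi(z^n)\|_Y\leq C_0/R,
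\end{equation}
and $\varphi\psi=\nu_1+\nu_2$ on $\T$, where
\begin{equation}\label{B2}\tag{B2}
\int_\T\nu_1\,dm=1,\qquad \|\nu_1\|_2\leq C_0,\qquad \|\nu_2\|_1\leq1/4 .
\end{equation}
\end{defn}

\begin{prop}\label{reduce}
If $(X,Y)$ admits blocks, then $\omega$ has zero divisors.
\end{prop}

\begin{proof}
We apply Lemma \ref{iteration} to the pairs $(f,g)\in\A\times\A$ for which $f$ has no zeros on $\T$. These include the unit vectors $f=z^{-k}/\omega_{-k}$ and $g=\omega_kz^{-k}$, for which $\|fg\|_1=e^{-\alpha(k)-\beta(k)}\to0$.

Let $(f,g)$ be any such pair with $h=fg\neq0$, and put $\eta=\|h\|_1$ and $H=|h|+\eta$. Choose a real trigonometric polynomial $b$ with
\[
e^{-1}\sqrt H\leq e^b|f|\leq e\sqrt H\quad\text{on }\T .
\]
Take a small $R$ from the definition of blocks, and apply Lemma \ref{outer} with $\kappa=\log(1/R)$. Set
\[
f_*=fO,\qquad g_*=g/O,\qquad \chi=|O|^2e^{-2(b+\kappa+1)} .
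\]
Here $\chi$ is defined on $\T$ and belongs to $\A$. We have $0<\chi\leq1$, and $\chi\geq e^{-4}$ on $G$. Since $f$ and $g$ are multipliers, we may choose $\varepsilon$ so that $\|f_*-f\|_X+\|g_*-g\|_Y\leq\sqrt\eta$.

By (ii) we have $|f_*|\leq e^2\sqrt H/R$ and $|\chi g_*|\leq|g|e^{-(b+\kappa+1)}\leq R\sqrt{|h|}$. Hence
\begin{equation}\label{envelopes}
\|f_*\|_2\leq\frac{e^2\sqrt{2\eta}}{R},\qquad \|\chi g_*\|_2\leq R\sqrt\eta,\qquad \|g_*\|_2\leq\frac{C_1}{\sqrt R},
\end{equation}
where $C_1$ depends only on $g$ and $b$. We require $R$ to be so small that $2C_1\sqrt R\leq\sqrt\eta$.

With $R$ and $O$ fixed, take a block with $n$ large. Put $t=1/(2C_0^2)$ and
\[
\tilde f=f_*\,\varphi(z^n),\qquad \tilde g=\frac{g_*}{\varphi(z^n)}-t\chi g_*\,\psi(z^n).
\]
Then $\tilde f$ has no zeros on $\T$. By Lemma \ref{sampling}, \eqref{B1} and \eqref{envelopes},
\[
\|\tilde f-f_*\|_X\leq2e^2\sqrt{2\eta},\qquad \|\tilde g-g_*\|_Y\leq2C_1\sqrt R+2tC_0\sqrt\eta\leq2\sqrt\eta .
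\]
So the first inequality of Lemma \ref{iteration} holds with an absolute constant.

The new product is $\tilde f\tilde g=h\big(1-t\chi\,\nu(z^n)\big)$, where $\nu=\varphi\psi$. For $0\leq s\leq t$, condition \eqref{B2} gives
\[
\|1-s\nu\|_1\leq(1-2s+s^2C_0^2)^{1/2}+\frac s4\leq1-\frac s2 .
\]
By \eqref{average} and (iii),
\[
\|\tilde f\tilde g\|_1\leq\eta-\frac t2\int_\T\chi|h|\,dm+o(1)\leq\Big(1-\frac{te^{-4}}{10}\Big)\eta+o(1).
\]
For large $n$, the second inequality holds with $\vartheta=1-te^{-4}/11$.
\end{proof}

\section{Constructing the blocks}\label{blocks}

Write $\gamma=\min(\alpha,\beta)$ and $\gamma_*(N)=\inf_{j\geq N}\gamma(j)$.

\subsection{Two large tails}

Here the exponential function is sufficient, and monotonicity plays no role.

\begin{prop}\label{fast}
If $\gamma_*(N)$ is not $O(N^\delta)$ for some $\delta>0$, then $(X,Y)$ or $(Y,X)$ admits blocks.
\end{prop}

\begin{proof}
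Since $\log(\theta^2e^{\theta^{-2}-1})=O((1-\theta)^2)$ as $\theta\to1$, we may fix $\theta\in(0,1)$ with
\begin{equation}\label{theta}
\theta^2e^{\theta^{-2}-1}<\theta^{-\delta}.
\end{equation}
Given $R\in(0,1)$, define $c=c(n)>0$ by
\begin{equation}\label{cdef}
\sum_{k\geq1}\Big(\frac{c^k}{k!}\Big)^2e^{-2\gamma(nk)}=R^2 .
\end{equation}
The sum is at most $e^{2c-2\gamma_*(n)}$, so $c(n)\to\infty$. Call $n$ \textit{good} if the terms with $k\leq\theta c$ contribute at least $R^2/2$.

\smallskip
\textit{Step 1: there are infinitely many good $n$.} Suppose that a large $n$ is not good. Since $\sum_k(c^k/k!)^2\leq e^{2c}$, some $k>\theta c$ satisfies $\gamma(nk)\leq c+\log(2/R)$. Put
\[
k'=\lfloor\theta^2c\rfloor,\qquad n'=\lceil nk/k'\rceil\geq n/\theta .
\]
Then $0\leq n'k'-nk\leq k'$. The increments of $\gamma$ tend to zero by \eqref{Ratio}, so $\gamma(n'k')\leq(1+o(1))c$ as $n\to\infty$. The term of index $k'$ in the equation \eqref{cdef} for $n'$ shows that $c(n')^{k'}/k'!\leq e^{\gamma(n'k')}$. By Stirling's formula and \eqref{theta},
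\[
c(n')\leq(1+o(1))\,\theta^2e^{\theta^{-2}-1}c(n)\leq\theta^{-\delta}c(n).
\]
If no large $n$ is good, iteration gives integers $n_l\geq\theta^{-l}$ with $c(n_l)=O(\theta^{-\delta l})$. Also $\gamma_*(n_l)\leq c(n_l)+\log(1/R)$. As $\gamma_*$ is non-decreasing, it follows that $\gamma_*(N)=O(N^\delta)$, a contradiction.

\smallskip
\textit{Step 2: the block.} For a good $n$, the terms with $k\leq\theta c$ contribute at least $R^2/4$ after $\gamma$ is replaced by a suitable one of $\alpha$ and $\beta$. The same choice works for arbitrarily small $R$ and, for each such $R$, for infinitely many $n$. Interchanging $X$ and $Y$ if necessary, we may assume that it is $\alpha$. Thus
\[
x_k=\frac{c^k}{k!}e^{-\alpha(nk)},\qquad S=\sum_{1\leq k\leq\theta c}x_k^2\geq R^2/4 .
\]
Let $\varphi(w)=e^{cw}$. The first two bounds in \eqref{B1} follow from \eqref{cdef}.

Let $s_k(x)=\sum_{i=0}^kx^i/i!$. Integrating the identity $(e^{-x}s_k(x))'=-e^{-x}x^k/k!$ term by term, we obtain
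\[
\Gamma_k(x):=k!\,x^{-k}e^{-x}s_k(x)=\frac{k!}{x^k}+\sum_{j\geq1}(-1)^j\frac{j}{k+j}\cdot\frac{x^j}{j!}.
\]
Define the convex combination
\[
\psi(w)=\sum_{1\leq k\leq\theta c}\frac{x_k^2}{S}\,\Gamma_k(cw).
\]
Its constant term is zero. The part of $\psi(z^n)$ with negative spectrum has $Y$-norm $S^{-1/2}\leq2/R$. For $j\geq1$ we have $|\psi_j|\leq c^j/j!$, so the part with positive spectrum has $Y$-norm at most $R$, by \eqref{cdef}. Finally,
\[
\varphi(w)\psi(w)=\sum_{1\leq k\leq\theta c}\frac{x_k^2}{S}\sum_{i=0}^k\frac{k!}{(k-i)!}(cw)^{-i}
\]
has mean $1$ and is bounded on $\T$ by $\sum_i\theta^i$. So \eqref{B1} and \eqref{B2} hold with $\nu_2=0$ and $C_0=\max(3,(1-\theta)^{-1})$.
\end{proof}

\subsection{One small tail}

If $\gamma$ grows slowly, good integers need not exist. We then obtain $\varphi$ from an extremal problem, and the large tail absorbs the growth of $1/\varphi$.

\begin{prop}\label{slow}
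Assume that $\alpha$ and $\beta$ are eventually non-decreasing, that $\gamma(N)=O(N^{1/4})$, and that $\beta(n)\geq n^{0.9}$ for infinitely many $n$. Then $(X,Y)$ admits blocks.
\end{prop}

\begin{proof}
Fix $R\in(0,1)$ and let $n$ be large with $\beta(n)\geq n^{0.9}$. Put $L=\lfloor n^{0.4}\rfloor$ and $A=\alpha(nL)$. Since $\gamma(nL)=O(n^{0.35})$ and $\beta(nL)\geq n^{0.9}$, we have $A=O(n^{0.35})$.

Equip the Hardy space $H^2$ in the variable $w$ with the equivalent inner product
\[
\langle\xi,\xi'\rangle=\sum_{k\geq0}\xi_k\overline{\xi_k'}\,v_k^2,\qquad v_0=1,\quad v_k=e^{-\alpha(n\min(k,L))}\quad(k\geq1),
\]
and denote its norm by $\|\cdot\|$. For large $n$, the sequence $v_k$ is non-increasing and $v_1\leq R$. Multiplication by $w$ is therefore a contraction. By von Neumann's inequality, $\|p\xi\|\leq\|p\|_\infty\|\xi\|$ for $p$ in the disk algebra. We also have $\|p-p(0)\|\leq R\|p\|_\infty$.

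\smallskip
\textit{Step 1: the extremal function.} Let $\K$ consist of the functions $\Phi\in H^2$ which are zero-free in $\D$ and satisfy $\Phi(0)=1$ and $\|\Phi-1\|\leq R$. By the theorems of Montel and Hurwitz, $\K$ is compact under locally uniform convergence. Choose $\Phi\in\K$ maximizing $V=\Re\Phi_1$, the real part of the coefficient of $w$. Multiplication by $e^{sw}$ with $s>0$ small increases this quantity. Hence $V>0$ and $\|\Phi-1\|=R$.

Since $\|\Phi\|_2\leq1+e^A$ and $\Phi(0)=1$, the $L^1$ means of $\log|\Phi|$ on circles are at most $B=2A+4$. So $\log|\Phi|$ is the Poisson integral of a measure of total variation at most $B$, and
\begin{equation}\label{harnack}
V\leq2B,\qquad |\Phi(w)|\geq\exp\Big(-\frac{2B}{1-|w|}\Big).
\end{equation}

Put $\xi=\Phi-1$ and $q_k=R^{-2}\langle w^k\Phi,\xi\rangle$. Then $q_0=1$ and $|q_1|\leq2$. Suppose that $q_k\neq0$ for some $k\geq2$, and choose $p=w+\zeta w^k$ with $\Re\langle p\Phi,\xi\rangle<0$. For small $s>0$, the function $\Phi e^{sp}$ lies in $\K$ and contradicts maximality. Therefore
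\begin{equation}\label{euler}
R^{-2}\langle p\Phi,\xi\rangle=\int_\T p\,\nu_1\,dm,\qquad \nu_1=1+q_1w^{-1},
\end{equation}
for all analytic polynomials $p$.

\smallskip
\textit{Step 2: dilation.} Put $r=1-1/L$, $\varphi(w)=\Phi(rw)$ and $\tau=2V/L$. By \eqref{harnack}, $\tau=O(n^{-0.05})$. The coefficient of $w$ in $e^{\tau w}\varphi$ has real part $rV+\tau>V$, so this function is not in $\K$. Thus
\[
R<\|e^{\tau w}\varphi-1\|\leq e^\tau\|\varphi-1\|+R(e^\tau-1).
\]
It follows that $\|\varphi-1\|\geq R(1-2\tau)$, and hence
\[
\Delta:=\sum_{k\geq1}(1-r^{2k})|\Phi_k|^2v_k^2\leq4\tau R^2 .
\]
Let $\tilde\xi=\sum_{k=1}^L\varphi_kw^k$. We have $(1-r^k)^2\leq1-r^{2k}$ for all $k$, and $r^{2k}\leq1-r^{2k}$ for $k>L$. Consequently
\[
\|\varphi-\Phi\|\leq\sqrt\Delta,\qquad \|\tilde\xi-\xi\|\leq2\sqrt\Delta .
\]

\smallskip
\textit{Step 3: the function $\psi$.} Let $a=R^{-2}\sum_{k=1}^L\overline{\varphi_k}\,v_k^2w^{-k}$, so that $\int_\T p\varphi a\,dm=R^{-2}\langle p\varphi,\tilde\xi\rangle$ for every analytic polynomial $p$. Subtracting \eqref{euler}, we get
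\begin{align*}
\Big|\int_\T p\,(\varphi a-\nu_1)\,dm\Big|
&=R^{-2}\big|\langle p(\varphi-\Phi),\tilde\xi\rangle+\langle p\xi+p-p(0),\tilde\xi-\xi\rangle\big|\\
&\leq5R^{-1}\sqrt\Delta\,\|p\|_\infty\leq10\sqrt\tau\,\|p\|_\infty .
\end{align*}
By the Hahn--Banach theorem, some measure on $\T$ of total variation at most $10\sqrt\tau$ has the same Fourier coefficients of index $\leq0$ as $\varphi a-\nu_1$. These coefficients vanish below $-L$. Convolve the measure with the de la Vall\'ee Poussin kernel of order $L$. The result is a trigonometric polynomial $\nu_2$ of degree at most $2L+1$, with the same coefficients of index $\leq0$ and with $\|\nu_2\|_1\leq30\sqrt\tau$.

Define $\psi=(\nu_1+\nu_2)/\varphi$. For large $n$, \eqref{B2} holds with $C_0=3$. The function $\psi-a=(\nu_1+\nu_2-\varphi a)/\varphi$ is holomorphic near $\overline\D$ and vanishes at $0$. So $\psi_0=0$, and $a$ is the part of $\psi$ with negative spectrum.

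It remains to check \eqref{B1}. We have $e^{-\alpha(nk)}\leq v_k$, with equality for $k\leq L$. Hence $\|\varphi(z^n)-1\|_X\leq R$ and $\|a(z^n)\|_Y\leq1/R$. By \eqref{harnack}, $|1/\varphi|\leq e^{2BL}$ on $\T$. Also $\|\nu_1+\nu_2\|_2=O(\sqrt L)$. Therefore
\[
\|1/\varphi(z^n)-1\|_Y+\|(\psi-a)(z^n)\|_Y=O\big(\sqrt L\,e^{2BL-\beta(n)}\big).
\]
This tends to zero, since $BL=O(n^{0.75})$ while $\beta(n)\geq n^{0.9}$.
\end{proof}

\section{The remaining weights}\label{final}

\subsection{Non-quasianalytic weights and bounded tails}

The next lemma collects cases known from the work of Wermer \cite{wermer} and Esterle \cite{esterle}. We include a short proof for completeness.

\begin{lem}\label{known}
The weight $\omega$ has zero divisors in each of these cases:
\begin{enumerate}[(i)]
\item $|\alpha(k)|+|\beta(k)|=O(k^{0.9})$;
\item $\alpha$ is bounded and $\beta\to+\infty$.
\end{enumerate}
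\end{lem}

\begin{proof}
For (i), take two non-zero Gevrey functions on $\T$ with disjoint supports and Fourier coefficients $O(\exp(-|k|^{0.95}))$.

For (ii), start with the constant $F_0=1/2$ and define analytic polynomials by
\[
F_{j+1}=F_j\Big(1+\tfrac12(1-|F_j|^2)z^{n_j}\Big)\quad\text{on }\T,
\]
where $n_j>2\deg F_j$. Since $x(3-x^2)/2\leq1$ on $[0,1]$, induction shows that $|F_j|\leq1$, that $F_j$ is zero-free in $\overline\D$, and that $F_j(0)=1/2$. As $\beta\to+\infty$, we may choose $n_j$ so large that $\|1/F_{j+1}-1/F_j\|_Y\leq2^{-j}$.

The increments $F_{j+1}-F_j$ are orthogonal. So $F_j$ converges in $H^2$ to some $f\neq0$ with $f(1-|f|^2)=0$, and thus $|f|=1$ almost everywhere. Since $\alpha$ is bounded, $F_j\to f$ in $X$, and $1/F_j-\overline{F_j}$ converges in $Y$ to some $g$ with constant term $3/2$. The products $1-|F_j|^2$ tend to zero in $L^1$, so $fg=0$.
\end{proof}

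\subsection{Weights growing in both directions}

\begin{lem}\label{growing}
If \eqref{Mon} holds and $\omega_k\to\infty$ as $|k|\to\infty$, then $\omega$ has zero divisors.
\end{lem}

\begin{proof}
If $\sum_k\omega_k^{-2}<\infty$, take $f=1-z$ and $g=\sum_{k\in\Z}z^k$. Assume that the series diverges, and let $s>0$. For large $n$, consider the sums $S_L=\sum_{0<|k|\leq L}\omega_{nk}^{-2}$. By monotonicity, $S_L\to\infty$, the increments of $S_L$ are at most $S_1\leq s$, and $S_{ML}\leq MS_L$ for all integers $M\geq1$. Choose $L$ with $s\leq S_L\leq2s$. Let $\psi$ be the Fej\'er kernel of degree $ML$, and let
\[
\varphi(w)=S_L^{-1}\sum_{0<|k|\leq L}\omega_{nk}^{-2}(1-w^k).
\]
Then $|\varphi(w)|\leq\min(2,L|1-w|)$ on $\T$. So for a large absolute constant $M$,
\begin{equation}\label{peak}
\|\varphi\psi\|_1\leq\frac14,\qquad \|\varphi(z^n)-1\|_X^2\leq\frac1s,\qquad \|\psi(z^n)-1\|_Y^2\leq2Ms .
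\end{equation}

We apply Lemma \ref{iteration} to pairs of trigonometric polynomials. These include the unit vectors $z^k/\omega_k$ and $1$, whose product is small. Let $h=fg\neq0$ and $\eta=\|h\|_1$. Choose $\varepsilon>0$ with $\int_\T(|f|+\varepsilon)(|g|+\varepsilon)\,dm\leq2\eta$. Partition $\T$ into finitely many arcs $I_i$ on which $(|f|+\varepsilon)/(|g|+\varepsilon)$ is within a factor $2$ of a constant $s_i$. Let $\chi_i$ be the Fej\'er means of $1_{I_i}$ of a common high order. Then $\chi_i\geq0$, $\sum_i\chi_i=1$, and
\[
\sum_i\int_\T\chi_i\Big(\frac{|f|^2}{s_i}+s_i|g|^2\Big)dm\leq9\eta,\qquad \sum_{i\neq j}\int_\T|h|\chi_i\chi_j\,dm\leq\frac\eta{10}.
\]
For one large $n$, take $\varphi^{(i)},\psi^{(i)}$ as in \eqref{peak} with $s=s_i$, and set
\[
\tilde f=f\sum_i\chi_i\,\varphi^{(i)}(z^n),\qquad \tilde g=g\sum_i\chi_i\,\psi^{(i)}(z^n).
\]
Since $\|\varphi^{(i)}\psi^{(j)}\|_1\leq2$, formula \eqref{average} gives $\|\tilde f\tilde g\|_1\leq\eta/4+\eta/5+o(1)\leq\eta/2$. Disjointness of spectra and \eqref{Ratio}, used as in Lemma \ref{sampling}, together with convexity, give
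\[
\|\tilde f-f\|_X^2\leq2\sum_{k\neq0}\omega_{nk}^2\int_\T|f|^2\sum_i\chi_i|\varphi^{(i)}_k|^2\,dm\leq18\eta .
\]
In the same way $\|\tilde g-g\|_Y^2\leq36M\eta$, and so Lemma \ref{iteration} applies.
\end{proof}

\subsection{Completing the proofs}

\begin{proof}[Proof of Theorem \ref{thmB}]
Both $\alpha$ and $\beta$ tend to $+\infty$, and $\gamma_*(N)$ is not $O(N^{\delta/2})$. Apply Propositions \ref{fast} and \ref{reduce}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
By \eqref{Mon}, $\alpha$ and $\beta$ have limits in $[-\infty,+\infty]$. We use the symmetries of Section \ref{prelim} freely. If at least one limit is finite, Lemma \ref{known} applies. If the limits are infinite and of opposite signs, we may assume that $\alpha\to-\infty$ and $\beta\to+\infty$, and Lemma \ref{growing} applies.

In the remaining case we may assume that both limits are $+\infty$. Then $\gamma_*(N)=\gamma(N)$ for large $N$. If $\gamma(N)$ is not $O(N^{1/4})$, use Propositions \ref{fast} and \ref{reduce}. If both $\alpha$ and $\beta$ are $O(N^{0.9})$, use Lemma \ref{known}(i). Otherwise $\gamma(N)=O(N^{1/4})$, and we may assume that $\beta(n)\geq n^{0.9}$ infinitely often. Then Propositions \ref{slow} and \ref{reduce} apply.

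So $\omega$ has zero divisors in every case, and Lemma \ref{hyper} provides the subspace.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
In case (i), the weights have positive limits $\lambda_+$ and $\lambda_-$ at $\pm\infty$. If these differ, then every number strictly between them is an eigenvalue of $T$ or of $T^*$. The corresponding eigenspace, or its orthogonal complement, is a non-trivial hyperinvariant subspace. If the limits are equal, rescale $T$ so that both are $1$. Then $\lambda_k-1$ eventually does not change sign at either end, so \eqref{Ratio} and \eqref{Mon} hold.

In case (ii), put $\tilde\omega_k=\sup_{j\geq k}\omega_j$. By power boundedness, this non-increasing weight defines an equivalent norm on $X$. It satisfies $\min(1,\lambda_k)\leq\tilde\omega_{k+1}/\tilde\omega_k\leq1$, so Theorem \ref{thmA} applies to $\tilde\omega/\tilde\omega_0$.
\end{proof}

\begin{thebibliography}{9}

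\bibitem{abks} D. Aharonov, C. B\'en\'eteau, D. Khavinson and H. Shapiro, \textit{Extremal problems for nonvanishing functions in Bergman spaces}, in: Selected Topics in Complex Analysis, Oper. Theory Adv. Appl. 158, Birkh\"auser, 2005, 59--86.

\bibitem{atzmon} A. Atzmon, \textit{On the existence of translation invariant subspaces of symmetric self-adjoint sequence spaces on $\Z$}, J. Funct. Anal. 178 (2000), 372--380.

\bibitem{brown} S. W. Brown, \textit{Some invariant subspaces for subnormal operators}, Integral Equations Operator Theory 1 (1978), 310--333.

\bibitem{domar} Y. Domar, \textit{Entire functions of order $\leq1$, with bounds on both axes}, Ann. Acad. Sci. Fenn. Math. 22 (1997), 339--348.

\bibitem{esterle} J. Esterle, \textit{Singular inner functions and biinvariant subspaces for dissymmetric weighted shifts}, J. Funct. Anal. 144 (1997), 64--104.

\bibitem{ev} J. Esterle and A. Volberg, \textit{Asymptotically holomorphic functions and translation invariant subspaces of weighted Hilbert spaces of sequences}, Ann. Sci. \'Ecole Norm. Sup. (4) 35 (2002), 185--230.

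\bibitem{malman} B. Malman, \textit{Revisiting mean-square approximation by polynomials in the unit disk}, arXiv preprint, April 2023.

\bibitem{shields} A. L. Shields, \textit{Weighted shift operators and analytic function theory}, in: Topics in Operator Theory, Math. Surveys 13, Amer. Math. Soc., 1974, 49--128.

\bibitem{wermer} J. Wermer, \textit{The existence of invariant subspaces}, Duke Math. J. 19 (1952), 615--622.

\end{thebibliography}

\end{document}
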